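\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[all]{xy}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Orb}{\mathbf O}
\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
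\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Norms on equivariant topological modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every finite group $G$, the spectrum of $G$-equivariant topological modular forms can be modeled by a commutative monoid in orthogonal $G$-spectra. It therefore carries all of the Hill--Hopkins--Ravenel norms, with no primes inverted. On geometric fixed points, the norms are the maps of moduli stacks that divide an oriented elliptic curve by a finite subgroup. These maps do not preserve Zariski open sets, so the norms cannot be built locally on the moduli stack. We instead build them one subgroup at a time, together with norms on the torsion points of the universal curve. The Serre--Tate theorem then makes each step $p$-adically rigid.
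\end{abstract}

\maketitle \setcounter{tocdepth}{2} \tableofcontents

\section{Introduction}

A commutative monoid in orthogonal $G$-spectra has more than a coherently commutative product. It also has multiplicative transfers, the norms of~\cite{HHR}, and we will call it a \emph{normed $G$-ring}. Blumberg and Hill~\cite{BH1,BH2} organized the weaker kinds of commutativity using $N_\infty$ operads and studied the norms that a ring induces on its modules. They proposed these module categories as a foundation for equivariant derived algebraic geometry, with topological modular forms as the motivating example. They also pointed to the basic obstacle, which is that inverting an element can destroy norms~\cite{HH}. A ring obtained by gluing affine pieces is therefore in general only an algebra over the linear isometries operad of the trivial universe. We call such an algebra an \emph{$E_\infty$ $G$-ring}.

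The principal example of a ring obtained by gluing is the spectrum $\TMF_G$ of equivariant topological modular forms, due to Lurie~\cite{EllIII}, Gepner--Meier~\cite{GM}, and Gepner--Linskens--Pol~\cite{GLP}. Write $K^*$ for the character group of $K$. For an abelian subgroup $K$, the $K$-fixed points of $\TMF_G$ are the functions on the moduli stack $\cX_K$ of oriented elliptic curves $E$ with a homomorphism $a\colon K^*\to E$. Thus $\TMF_G$ is not a Borel theory; it is the elliptic analogue of equivariant $K$-theory. Joachim~\cite{Joachim} showed that equivariant $K$-theory is normed by using an operator-theoretic model. No such model is available for $\TMF_G$, and to our knowledge it has remained open whether it has norms. We show that it does.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group. There is a commutative monoid in orthogonal $G$-spectra whose underlying $E_\infty$ $G$-ring is equivalent to $\TMF_G$. For $\ell\geq3$ prime to $|G|$ the same is true of the theory $\TMF(\ell)_G$ with full level $\ell$ structure, compatibly with the action of $\GL_2(\bZ/\ell)$.
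\end{theorem}

The norms have an algebro-geometric description. Let $\cU_K\subseteq\cX_K$ be the open substack on which $a$ is injective on every geometric fiber. Its ring of functions $\cO(\cU_K)$ is the ring of geometric fixed points $\Phi^K\TMF_G$.

\begin{theorem}\label{thm:isog}
The structure in Theorem~\ref{thm:main} can be chosen so that, for abelian subgroups $K\subseteq H$, the map $\Phi^K\TMF_G\to\Phi^H\TMF_G$ induced by the norm is pullback along
\[
\cU_H\longrightarrow\cU_K,\qquad E\longmapsto E/a\big((H/K)^*\big).
\]
This is an identification of diagrams of $E_\infty$ rings, indexed by the orbits with abelian stabilizers.
\end{theorem}

For example, take $G=C_p$. The norm of the $j$-invariant is the function of a curve $E$ and a $p$-torsion point $P$ that equals $j(E/\langle P\rangle)$ when $P\neq0$ and $j(E)^p$ when $P=0$. The two formulas are compatible in characteristic $p$ because the Frobenius isogeny raises $j$ to the $p$th power. The theorems above are a coherent form of this congruence, for all finite groups.

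\begin{corollary}\label{cor:modules}
The category of $\TMF_G$-modules is $G$-symmetric monoidal: it has internal norms $N^T$ for all finite $G$-sets $T$, and these satisfy the double coset formula. For every $G$-space $Y$, the rings $\TMF_H^0(Y)$ for $H\subseteq G$ form a Tambara functor.
\end{corollary}

Theorem~\ref{thm:isog} also shows why the usual way of putting structure on $\TMF$ is unavailable. An isogeny moves a point of the moduli stack, and so the norms do not come from a sheaf of normed rings on its \'etale site (Proposition~\ref{prop:nosheaf}). We work globally on the stack and induct over subgroups instead.

Suppose that the norms have been built below $H$. They determine norms into a generalized Tate construction, and we have to show that these agree coherently with the maps given by isogenies. The relevant spaces of $E_\infty$ maps are far from discrete. The main idea is to strengthen the induction, so that it also produces norms on the rings of functions on the torsion subgroups of the universal curve. A norm then comes with a homomorphism of $p$-divisible groups, and the spectral Serre--Tate theorem shows that the $p$-complete comparison problem has a contractible space of solutions. What is left is a rational problem. Its obstruction groups vanish because an orbit category is rationally acyclic.

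The relation between power operations and isogenies goes back to Ando~\cite{Ando} and Ando--Hopkins--Strickland~\cite{AHS}, and Section~\ref{sec:homotopy} adapts their use of the Frobenius congruence. Equivariant elliptic power operations were constructed at the Tate curve by Ganter~\cite{Ganter} and over the complex numbers by Barthel--Berwick-Evans--Stapleton~\cite{BBS}. Wimmer~\cite{Wimmer} showed that when $|G|$ is inverted, a normed ring is the same as its diagram of geometric fixed points. Balderrama--Davies--Linskens~\cite{BDL} proved a rational global version. Their bibliography lists a paper on separable isogenies and geometric norms in equivariant elliptic cohomology, which we have not seen. We therefore claim no novelty for the diagram of isogenies itself, or for the theorems with $|G|$ inverted; the content of this paper lies at the primes dividing $|G|$. Our gluing step is a form of isotropy separation, which for normed $C_p$-rings was studied by Yang~\cite{Yang}. The division into a $p$-complete and a rational problem is modeled on the construction of $\TMF$ in~\cite{Behrens}.

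There are two things that we do not prove. The construction involves choices, and we make no uniqueness statement. We also treat one group at a time, and so we do not show that the norms are compatible with inflation, as ultra-commutativity in the sense of~\cite{Schwede} would require.

\section{Review of normed rings}

In this section, we recall the geometric fixed point diagram of a normed ring and record a procedure for building normed rings one conjugacy class at a time.

Let $\CAlg$ be the $\infty$-category of $E_\infty$ rings. For a family $\cF$ of subgroups of $G$, let $\Orb_\cF$ be the category of orbits with stabilizers in $\cF$, and let $\Orb_\cF^\simeq$ be its maximal subgroupoid. We write $\Orb_G$ for the whole orbit category, $\Ab$ for the family of abelian subgroups, and $B(K)$ for the value of a diagram $B$ at $G/K$. A $G$-spectrum $R$ is \emph{$\cF$-complete} if $R\simeq F(E\cF_+,R)$.

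Let $\cN$ be the $\infty$-category of normed $G$-rings; see~\cite{LLP} for the comparison between commutative monoids and the $\infty$-categorical definition. It is presentable, and the forgetful functor to $E_\infty$ $G$-rings is conservative and preserves limits. For $R\in\cN$ there are natural norm maps $N_K^H\colon\pi_0R^K\to\pi_0R^H$, which make $\underline\pi_0R$ a Tambara functor~\cite{Brun}.

A normed ring determines two diagrams,
\[
\Fix R\colon\Orb_G^{op}\to\CAlg,\quad G/K\mapsto R^K,
\qquad
\Phi R\colon\Orb_G\to\CAlg,\quad G/K\mapsto\Phi^KR.
\]
The first depends only on the underlying $E_\infty$ $G$-ring. The second is constructed in~\cite{Wimmer,BDL}. Its maps are the \emph{geometric norms}
\[
\Phi^KR\simeq\Phi^HN_K^HR\longrightarrow\Phi^HR,
\]
which carry the image of $f\in\pi_0R^K$ to the image of $N_K^Hf$. The canonical maps $R^K\to\Phi^KR$ give a map $\Fix R\to\Phi R$ on $\Orb_G^\simeq$. All of this is compatible with restriction to subgroups. That is, $\cN$ and the diagram categories are $G$-categories (presheaves of $\infty$-categories on $\Orb_G$), and $\Fix$ and $\Phi$ are $G$-functors.

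Let $\rho_K$ be the right adjoint of the functor $\Phi^K$ from $E_\infty$ $G$-rings to $E_\infty$ rings with an action of the Weyl group $W_GK$. The ring $\rho_KC$ is complete for every family containing $K$. It vanishes on subgroups that contain no conjugate of $K$, and $(\rho_KC)^K\simeq\Phi^K\rho_KC\simeq C$.

\begin{proposition}\label{prop:rho}
The functor $R\mapsto\Phi R|_\cF$ from $\cN$ to diagrams on $\Orb_\cF$ has a right adjoint $\rho_\cF$, which commutes with restriction to subgroups. The counit identifies the underlying $E_\infty$ $G$-ring of $\rho_\cF B$ with the product of the $\rho_KB(K)$ over the conjugacy classes in $\cF$. In particular, a map of presheaves $A\to\Fix\rho_\cF B$ is the same as a map $A\to B$ on $\Orb_\cF^\simeq$.
\end{proposition}

\begin{proof}
It suffices to treat the family of all subgroups, since a diagram on $\Orb_\cF$ can be extended by zero rings. The functor $\Phi$ preserves sifted colimits and finite coproducts, so it has a right adjoint.

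The free normed ring on a $G$-spectrum $Y$ is $\bigvee_n(E_G\Sigma_n)_+\wedge_{\Sigma_n}Y^{\wedge n}$. Its $H$-geometric fixed points are the wedge, over isomorphism classes of finite $H$-sets $\coprod_iH/L_i$, of the homotopy orbits of $\bigwedge_i\Phi^{L_i}Y$ under the automorphism group. This is the free $E_\infty$ ring on $\bigvee_{(L)}(\Phi^LY)_{hW_HL}$. Hence $\Phi$ takes the free normed ring on $Y$ to the free diagram on $(\Phi^KY)_K$; this is the calculation underlying~\cite{Wimmer}. Passing to right adjoints gives the product formula. The product commutes with restriction because $(\Phi^K)_K$ commutes with induction.

For the last statement, the left adjoint of $\Fix$ on $E_\infty$ $G$-rings takes $A$ to a ring whose $K$-geometric fixed points are $A(K)$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $\cF'$ be a family obtained from $\cF$ by adding the conjugacy class of $H$. Let $R$ be an $\cF$-complete normed ring, and let $B\to\Phi R|_{\cF'}$ be a map of diagrams on $\Orb_{\cF'}$ that is an equivalence on $\Orb_\cF$. Form the pullback of normed rings
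\[
R'=R\times_{\rho_{\cF'}(\Phi R|_{\cF'})}\rho_{\cF'}B.
\]
Then $R'$ is $\cF'$-complete, the map $R'\to R$ is an equivalence on $K$-fixed points for $K\in\cF$, the map $\Phi R'|_{\cF'}\to B$ is an equivalence, and
\[
(R')^H\simeq R^H\times_{\Phi^HR}B(H).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rho} the factors indexed by $\cF$ cancel, and the underlying ring of $R'$ is $R\times_{\rho_H\Phi^HR}\rho_HB(H)$. The assertions now follow from the properties of $\rho_H$ listed above.
\end{proof}

\section{Equivariant elliptic cohomology and isogenies}

In this section, we describe the two diagrams that will become $\Fix\TMF_G$ and $\Phi\TMF_G$. We then enlarge them to keep track of torsion points.

\subsection{Moduli of oriented elliptic curves}

An elliptic curve $E$ over an $E_\infty$ ring $S$ means a strict elliptic curve over $\tau_{\geq0}S$, in the sense of~\cite{EllI}. It is a flat spectral scheme whose functor of points is an \'etale sheaf of connective $\bZ$-modules. We write $E(S)$ for $E(\tau_{\geq0}S)$. An orientation is a map $\bZ[2]\to E(S)$ whose Bott map is an equivalence. It identifies $\pi_2S$ with the module $\omega_E$ of invariant differentials of the underlying classical curve. Oriented curves are classified by a nonconnective spectral Deligne--Mumford stack. Its underlying stack is the classical moduli stack, and its structure sheaf is even and weakly periodic~\cite[7.2.10, 7.3.1]{EllII}.

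Fix $\ell\geq3$ prime to $|G|$ and put $\Gamma=\GL_2(\bZ/\ell)$. \emph{Until Section~\ref{sec:level}, we invert $\ell$ and give all curves a full level $\ell$ structure.} The moduli stack is then $\Spec\TMF(\ell)$, and $\pi_0\TMF(\ell)$ is smooth over $\bZ[1/\ell]$~\cite[4.7.2]{KM}. Level structures are transported along isogenies of degree prime to $\ell$.

For $K\subseteq G$, let $P_K$ be the connective $\bZ$-module $\Map((G/K)_{hG},BU(1))$. It is contravariant in $G/K$ and receives a natural map from $\bZ[2]$. Its nonzero homotopy groups are $\pi_0P_K=K^*$ and $\pi_2P_K=\bZ$.

\begin{definition}
For an abelian subgroup $K$, let $\cX_K(S)$ be the space of elliptic curves $E$ over $S$ with a map $a\colon P_K\to E(S)$ that restricts to an orientation on $\bZ[2]$. Let $\cU_K\subseteq\cX_K$ be the open locus where $K^*\to E$ is injective on geometric fibers. For a finite abelian group $\Lambda$, let $\cX_K[\Lambda]$ and $\cU_K[\Lambda]$ parametrize in addition a map $\Lambda\to E(S)$. We write
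\[
A_\Lambda(K)=\cO(\cX_K[\Lambda])\qquad\text{and}\qquad B_\Lambda(K)=\cO(\cU_K[\Lambda]).
\]
\end{definition}

A splitting $P_K\simeq\bZ[2]\oplus K^*$ identifies $\cX_K[\Lambda]$ with $\Hom(K^*\oplus\Lambda,E)$, which is finite and flat over $\TMF(\ell)$. The locus $\cU_K[\Lambda]$ is the complement of the zero loci of the sections $a(\chi)$ for $\chi\neq0$, and so it is affine. All of these rings are therefore even and weakly periodic.

An arrow $G/K\to G/H$ induces a map $P_H\to P_K$. Precomposition gives $\cX_K[\Lambda]\to\cX_H[\Lambda]$, and so $A_\Lambda$ is a presheaf on $\Orb_\Ab$. The spectrum $\TMF(\ell)_G$ of~\cite{EllIII,GM,GLP} is an $\Ab$-complete $E_\infty$ $G$-ring whose presheaf of fixed points on $\Orb_\Ab$ is $A_0$. We will see in Corollary~\ref{cor:unique} that this characterizes it.

The stacks $\cU_K$ have the opposite variance. For $H$ abelian, the map $P_H\to P_K$ is surjective on $\pi_0$, and its fiber is the discrete group $(H/K)^*$. Given a point $(E,a)$ of $\cU_H$, form the pushout of \'etale sheaves
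\[
E_K=E\amalg_{P_H}P_K=E/a\big((H/K)^*\big).
\]
The group $(H/K)^*$ acts freely on $E$. Hence $E_K$ is an elliptic curve and $E\to E_K$ is finite \'etale. In particular the quotient map preserves Bott maps, and $E_K$ with its map from $P_K$ is a point of $\cU_K$. Since pushouts are functorial, the maps $\cU_H[\Lambda]\to\cU_K[\Lambda]$ make $B_\Lambda$ a functor $\Orb_\Ab\to\CAlg$. On $\Orb_\Ab^\simeq$ there is a restriction map $A_\Lambda\to B_\Lambda$.

\subsection{The Thom isomorphism}

Let $H$ be abelian and let $V$ be the sum of its nontrivial complex characters. The presheaf $A_\Lambda$ extends by limits to a reduced cohomology theory $\widetilde A_\Lambda$ on pointed $H$-spaces. We use the following result of Gepner and Meier~\cite[\S\S8--9]{GM}; see also~\cite{GLP}. The case of general $\Lambda$ follows from the case $\Lambda=0$ by finite flat base change.

\begin{theorem}\label{thm:thom}
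The $A_\Lambda(H)$-module $I=\widetilde A_\Lambda(S^V)$ is invertible. The map $I\to A_\Lambda(H)$ induced by $S^0\to S^V$ is the tensor product, over $\chi\neq0$, of the pullbacks of $\cO_E(-0)\to\cO_E$ along $a(\chi)$. For a finite pointed $H$-complex $Y$, the product map
\[
I\otimes_{A_\Lambda(H)}\widetilde A_\Lambda(Y)\longrightarrow\widetilde A_\Lambda(S^V\wedge Y)
\]
is an equivalence.
\end{theorem}

In particular, $B_\Lambda(H)$ is the localization $A_\Lambda(H)[I^{-1}]$.

\begin{lemma}\label{lem:tate}
Let $R$ be an $E_\infty$ $G$-ring with a map $\alpha\colon A_\Lambda\to\Fix R$ on $\Orb_\Ab$.
\begin{enumerate}
\item If $\alpha$ is an equivalence at all subgroups of $H$, then $\Phi^HR\simeq B_\Lambda(H)$.
\item Suppose that $\alpha$ is an equivalence at the proper subgroups of $H$, and that the restriction of $R$ to $H$ is complete for this family. Then
\[
R^H\simeq A_\Lambda(H)^\wedge_I\qquad\text{and}\qquad\Phi^HR\simeq A_\Lambda(H)^\wedge_I[I^{-1}].
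\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the map of $H$-spectra $I\otimes_{A_\Lambda(H)}R\to F(S^V,R)$. In the first case it is an equivalenc e on all fixed points, by Theorem~\ref{thm:thom}. In the second case it is an equivalence on the fixed points of proper subgroups, and both sides are complete. So in both cases it is an equivalence, and
\[
\Phi^HR=\colim_k\,(S^{kV}\wedge R)^H\simeq R^H[I^{-1}].
\]
The sphere $S(\infty V)$ is a universal space for the proper subgroups. In the second case we therefore have $R^H\simeq\lim_k\widetilde A_\Lambda(S(kV)_+)\simeq\lim_kA_\Lambda(H)/I^k$.
\end{proof}

\begin{corollary}\label{cor:unique}
Any two $\Ab$-complete $E_\infty$ $G$-rings whose presheaves of fixed points on $\Orb_\Ab$ are equivalent to $A_0$ are equivalent.
\end{corollary}

\begin{proof}
Call them $R$ and $R'$. By completeness, $\Fix R\simeq\Fix R'$ on all orbits. Let $Q$ be the value of the left adjoint of $\Fix$ on this presheaf. For abelian $K$, both $\Phi^KQ\to\Phi^KR$ and $\Phi^KQ\to\Phi^KR'$ are the localization $A_0(K)\to B_0(K)$. The maps $R\to R\wedge_QR'\leftarrow R'$ therefore become equivalences after $\Ab$-completion.
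\end{proof}

\subsection{Torsion systems}

Let $X_\Lambda$ be the $G$-space with fixed points $X_\Lambda^K=\Map_\bZ(\Lambda,P_K)$. It is contravariant in $\Lambda$, and $X_0$ is a point.

\begin{definition}
A \emph{torsion system} in a $G$-category is a functor $\Lambda\mapsto R_\Lambda$ on finite abelian groups, together with maps of $G$-spaces
\[
X_\Lambda\longrightarrow\underline{\Map}(R_\Lambda,R_0)
\]
that are natural in $\Lambda$ and select the identity when $\Lambda=0$. We call these the \emph{structure maps}.
\end{definition}

Torsion systems form a full subcategory of the category of $G$-functors out of a fixed $G$-category. Consequently $G$-functors act on torsion systems, and $G$-adjunctions induce adjunctions. In particular, Proposition~\ref{prop:rho} and Lemma~\ref{lem:glue} hold for torsion systems, and equally for torsion systems with an action of $\Gamma$. For covariant diagrams, the structure maps amount to maps $R_\Lambda(K)\to R_0(K)^{X_\Lambda^K}$ that are natural in $\Lambda$ and $G/K$.

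A point $x\in X_\Lambda^K$ defines a map $\cX_K\to\cX_K[\Lambda]$ by $(E,a)\mapsto(E,a,a\circ x)$, and likewise for $\cU_K$. These maps are natural for both precomposition and pushout. They make $A=(A_\Lambda)$ a torsion system of presheaves and $B=(B_\Lambda)$ a torsion system of covariant diagrams. The restriction $A\to B$ is a map of torsion systems on $\Orb_\Ab^\simeq$. The group $\Gamma$ acts on all of this through the level structure.

\section{The norm on homotopy groups}\label{sec:homotopy}

In this section, we set up the induction and carry out the part of it that belongs to classical algebraic geometry.

\begin{definition}
Let $\cF$ be a family of abelian subgroups. An \emph{$\cF$-model} consists of the following $\Gamma$-equivariant data.
\begin{enumerate}
\item A torsion system $R$ of $\cF$-complete normed rings.
\item A map of torsion systems $\alpha\colon A\to\Fix R$ on $\Orb_\Ab$ that is an equivalence on $\Orb_\cF$.
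\item An equivalence of torsion systems $\beta\colon\Phi R|_\cF\simeq B|_\cF$.
\item A homotopy on $\Orb_\cF^\simeq$ between $A\to\Fix R\to\Phi R\simeq B$ and the restriction map.
\end{enumerate}
\end{definition}

Fix an $\cF$-model $R$ and an abelian subgroup $H\notin\cF$ whose proper subgroups all lie in $\cF$. Put $T_\Lambda=\Phi^HR_\Lambda$ and $W=W_GH\times\Gamma$. By Lemma~\ref{lem:tate},
\[
R_\Lambda^H\simeq A_\Lambda(H)^\wedge_I\qquad\text{and}\qquad T_\Lambda\simeq A_\Lambda(H)^\wedge_I[I^{-1}].
\]
These rings are even and weakly periodic, and their rings $\pi_0$ are noetherian and torsion-free. The map $A(H)\to T$ induced by $\alpha$ inverts $I$. It therefore factors uniquely through a $W$-equivariant map of torsion systems
\[
g\colon B(H)\longrightarrow T.
\]
Let $(E,a)$ be the resulting point of $\cU_H(T_0)$. Then $T_\Lambda$ is the ring of functions on $E[\Lambda]=\Hom(\Lambda,E)$.

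Let $\cK$ be the category of arrows $G/K\to G/H$ with $K\in\cF$. It is equivalent to the orbit category of the proper subgroups of $H$. Each object of $\cK$ gives two maps $B_\Lambda(K)\to T_\Lambda$:
\[
c\colon B_\Lambda(K)\simeq\Phi^KR_\Lambda\to\Phi^HR_\Lambda=T_\Lambda,
\qquad
c'\colon B_\Lambda(K)\to B_\Lambda(H)\xrightarrow{g}T_\Lambda.
\]
The first comes from the norms of $R$, and the second comes from isogenies.

\begin{proposition}\label{prop:classical}
The maps $c$ and $c'$ agree on homotopy groups.
\end{proposition}

We prove this in three lemmas. We may assume that the arrow $G/K\to G/H$ is the projection for a subgroup $K\subset H$. In the rest of this section all curves are classical, and $E[\infty]$ denotes the torsion of $E$.

Let $C$ be the image of $\pi_0R_0^H$ in $\pi_0T_0$. It is noetherian and $I$-adically complete, and $\pi_0T_0=C[I^{-1}]$. Every maximal ideal of $C$ contains the image of $I$, and so has finite residue field. The curve $E$ and the homomorphism $a\colon H^*\to E$ are defined over $C$. By flatness, the image of $\pi_0R_\Lambda^H$ in $\pi_0T_\Lambda$ is $\cO(E_C[\Lambda])$.

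Take $K=e$. On $\pi_0$, the map $c$ is the norm $N_e^H$ followed by $\pi_0R_\Lambda^H\to\pi_0T_\Lambda$. It therefore takes values in $\cO(E_C[\Lambda])$. For $\Lambda=0$ it classifies a curve $E'$ with level structure over $C$. For varying $\Lambda$ it defines a homomorphism
\[
\psi\colon E_C[\infty]\longrightarrow E'[\infty].
\]

\begin{lemma}\label{lem:curve}
The divisor $D=\sum_{\chi\in H^*}[a(\chi)]$ is a subgroup of $E_C$. There is an isomorphism $E_C/D\cong E'$, respecting level structures, under which $\psi$ is the restriction of the quotient map.
\end{lemma}

\begin{proof}
Over $C[I^{-1}]$, the divisor $D$ is the constant subgroup $H^*$. Being a subgroup is a closed condition~\cite[1.3.7]{KM}, and $C\to C[I^{-1}]$ is injective. So $D$ is a subgroup over $C$.

The map $c$ respects the structure map given by the identity element of $\pi_0X_{H^*}^H=\Hom(H^*,H^*)$, and this element restricts to zero at the trivial subgroup. Hence $\psi$ kills $D$ over $C[I^{-1}]$, and therefore over $C$. It thus factors through a homomorphism $\bar\psi\colon(E_C/D)[\infty]\to E'[\infty]$.

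Let $y$ be a closed point of $\Spec C$, of characteristic $p$. Since $I$ vanishes at $y$, the map $a_y$ factors through an injection $L^*\to E_y$ for a proper subgroup $L\subset H$. The evaluation $\pi_0R_\Lambda^H\to\cO(E_y[\Lambda])$ then factors through restriction to $L$, and further through $\pi_0\Phi^LR_\Lambda\cong\pi_0B_\Lambda(L)$. If $L\subseteq L'\subsetneq H$, then the transfer $\tr_{L'}^H(1)$ vanishes in $C$ and restricts to $[H:L']$ at $L$. So $p$ divides all of these indices, and $[H:L]=p^m$ for some $m$.

The group $G$ acts trivially on $\pi_0A_\Lambda(e)$, so the double coset formula gives
\[
\res^H_LN_e^H(f)=N_e^L(f)^{p^m}.
\]
Because $R$ is an $\cF$-model, $N_e^L$ is given over $\cU_L$ by the quotient isogeny. It follows that $E'_y$ is the Frobenius twist $(E_y/L^*)^{(p^m)}$ with the transported level structure, and that $\psi_y$ is the restriction of
\[
E_y\longrightarrow E_y/L^*\longrightarrow(E_y/L^*)^{(p^m)}.
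\]
The kernel of this isogeny is $p^m\sum_{\chi\in L^*}[a_y(\chi)]=D_y$. Hence $\bar\psi_y$ is induced by an isomorphism of curves with level structure.

By the Serre--Tate theorem~\cite[2.9.1]{KM}, the same holds over every artinian quotient of the local ring at $y$. The lemma asserts the equality of two ring maps $\pi_0\TMF(\ell)\to C$, and of two ring maps into each $\cO(E_C[\Lambda])$. By Krull's intersection theorem, these equalities can be checked on such artinian quotients.
\end{proof}

From now on we also write $\psi$ for the isogeny $E_C\to E'$.

\begin{lemma}\label{lem:bott}
The maps $c,c'\colon B_0(e)\to T_0$ agree on $\pi_2$.
\end{lemma}

\begin{proof}
Write $\omega=\pi_2B_0(e)$, and let $\omega_C\subseteq\pi_2T_0$ be the image of $\pi_2R_0^H$. This is the module of invariant differentials of $E_C$. The quotient isogeny preserves orientations, so $c'$ is given on $\pi_2$ by $\psi^*\colon\omega\to\omega_C$.

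Let $Y$ be a finite complex with trivial action. The cotensor $R_0^Y$ is a normed ring with $\Phi(R_0^Y)\simeq(\Phi R_0)^Y$. For $Y=S^2$, the norm gives a map
\[
\pi_0B_0(e)\oplus\omega\longrightarrow\pi_0R_0^H\oplus\pi_2R_0^H\longrightarrow C\oplus\omega_C
\]
that agrees with $c$ on $\pi_0\oplus\pi_2$. Hence $c$ restricts to a map $\nu\colon\omega\to\omega_C$. Now let $Y_n=S^1\cup_ne^2$. The pinch map $Y_n\to S^2$ induces reduction of $\pi_2$ modulo $n$. By naturality, the norm on $R_0^{Y_n}$ induces the reduction $\omega/n\to\omega_C/n$ of $\nu$.

Regard $Y_n$ as the $2$-skeleton of $\Map_\bZ(\bZ/n,\bZ[2])=BC_n$, which maps to $X_{\bZ/n}$. The structure maps then give a map of normed rings $R_{\bZ/n}\to R_0^{Y_n}$. The composite $Y_n\to BC_n\to\mathbb{CP}^\infty$ is the pinch map followed by the inclusion of $S^2$. By the definition of the Bott map, the induced map on $\pi_0$ of the fixed points is therefore restriction from $E[n]$ to the first-order neighborhood of its zero section, whose conormal module is $\omega_E/n$. This map commutes with $N_e^H$, and the norm on $R_{\bZ/n}$ induces pullback along $\psi$. So $\nu\equiv\psi^*$ modulo $n$.

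This holds for all $n\geq1$. The maximal ideals of $C$ have positive characteristic, so $\bigcap_nn\,\omega_C=0$ by Krull's theorem. Thus $\nu=\psi^*$.
\end{proof}

\begin{lemma}\label{lem:allK}
For every proper subgroup $K\subset H$, the maps $c$ and $c'$ agree on $\pi_0B_\Lambda(K)$.
\end{lemma}

\begin{proof}
We work over $\pi_0T_0$. The map $c$ classifies a point $(E'',a'')$ of $\cU_K$ together with a homomorphism $\psi_K\colon E[\infty]\to E''[\infty]$. By compatibility with the structure maps, $\psi_K\circ a$ is the composite $H^*\to K^*\to E''$. By compatibility with $G/e\to G/K$, we have $E''/a''(K^*)=E'$ and $q\circ\psi_K=\psi$ on torsion, where $q\colon E''\to E'$ is the quotient map.

Let $q^\vee$ be the dual isogeny. The isogeny $q^\vee\psi\colon E\to E''$ restricts to $|K|\psi_K$ on torsion. It therefore kills the $|K|$-torsion of $E$, and so equals $|K|\phi$ for an isogeny $\phi$. Then $\phi$ restricts to $\psi_K$, and $q\phi=\psi$. So $\phi$ has degree $[H:K]$ and kills $a((H/K)^*)$. This identifies $\phi$ with the quotient map that defines $c'$, compatibly with $a''$. The level structures correspond because they do so after applying $q$.
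\end{proof}

Since $B_0(e)\to B_\Lambda(K)$ is a map of even weakly periodic rings, $\pi_*B_\Lambda(K)$ is generated by its $\pi_0$ and by $\pi_*B_0(e)$. Lemmas~\ref{lem:curve}, \ref{lem:bott}, and~\ref{lem:allK} therefore prove Proposition~\ref{prop:classical}.

\section{The construction of the norms}

In this section, we promote Proposition~\ref{prop:classical} to a coherent homotopy and use it to complete the induction. We then remove the level structure.

\subsection{The inductive step}\label{sec:step}

We keep the notation of Section~\ref{sec:homotopy}. For an $E_\infty$ $T_0$-algebra $S$, put $S_\Lambda=S\otimes_{T_0}T_\Lambda$. It has structure maps $S_\Lambda\to S^{X_\Lambda^H}$. For an object $G/K\to G/H$ of $\cK$, let $Z_K(S)$ be the space of maps $B_\Lambda(K)\to S_\Lambda$, natural in $\Lambda$, together with a natural homotopy filling the square
\[
\xymatrix{
B_\Lambda(K)\ar[r]\ar[d]&S_\Lambda\ar[d]\\
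B_0(K)^{X_\Lambda^K}\ar[r]&S^{X_\Lambda^H}.
}
\]
As in the definition of a torsion system, the homotopy is the constant one for $\Lambda=0$. Since $T_\Lambda$ is a dualizable $T_0$-module, $Z_K$ preserves limits. When $S$ is a $W$-equivariant $T_0$-algebra, put
\[
Z(S)=\Big(\lim_{\cK^{op}}Z_K(S)\Big)^{hW}.
\]
Both $c$ and $c'$ are points of $Z(T_0)$.

\begin{proposition}\label{prop:path}
The points $c$ and $c'$ lie in the same component of $Z(T_0)$.
\end{proposition}

\begin{proof}
If $H$ is trivial then $\cK$ is empty, and there is nothing to prove. Assume that $H\neq e$.

Let $Z_K^\circ(S)\subseteq Z_K(S)$ consist of the points that induce the same maps on homotopy groups as $c'$. Let $Z^\circ(S)\subseteq Z(S)$ be the corresponding limit; it is a union of components. By Proposition~\ref{prop:classical}, the images of $c$ and $c'$ lie in $Z^\circ(S)$ for every $S$.

Put $\widehat T=\prod_p(T_0)^\wedge_p$. Since $\pi_*T_0$ is even and torsion-free, all of the rings in the $W$-equivariant arithmetic pullback square
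\[
\xymatrix{
T_0\ar[r]\ar[d]&\widehat T\ar[d]\\
T_0\otimes\bQ\ar[r]&\widehat T\otimes\bQ
}
\]
are even. By Lemma~\ref{lem:padic}, each $Z_K^\circ(\widehat T)$ is contractible. Hence $Z^\circ(\widehat T)$ is contractible.

Let $S$ be either of the rings in the bottom row. By Lemma~\ref{lem:rational}, each $Z_K^\circ(S)$ is simply connected, and its homotopy groups at $c'$ are constant functors on $\cK$ with values in $\bQ$-vector spaces. The nerve of $\cK$ is $E\mathcal P/H$, where $\mathcal P$ is the family of proper subgroups of $H$. The space $E\mathcal P$ is contractible and $H$ is finite, so this nerve has the rational cohomology of a point. The finite group $W$ has no higher rational cohomology. The Bousfield--Kan spectral sequences for the limit over $\cK$ and for the homotopy fixed points are thus concentrated on the zero line. It follows that $Z^\circ(S)$ is simply connected.

We conclude that $Z^\circ(T_0\otimes\bQ)\times_{Z^\circ(\widehat T\otimes\bQ)}Z^\circ(\widehat T)$ is connected. Since $Z$ preserves pullbacks, this space is a component of $Z(T_0)$, and it contains both $c$ and $c'$.
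\end{proof}

\begin{theorem}\label{thm:model}
There is an $\cF$-model for every family $\cF$ of abelian subgroups.
\end{theorem}

\begin{proof}
The zero ring is a model for the empty family. Suppose that $R$ is an $\cF$-model, let $H$ be as above, and let $\cF'$ be obtained from $\cF$ by adding the conjugacy class of $H$.

There are no arrows from $G/H$ to objects of $\Orb_\cF$. A $\Gamma$-equivariant map of torsion systems $B|_{\cF'}\to\Phi R|_{\cF'}$ therefore consists of three things: a $\Gamma$-equivariant map on $\Orb_\cF$, a $W$-equivariant map $B(H)\to T$, and a path between the two resulting points of $Z(T_0)$. We take $\beta^{-1}$, the map $g$, and a path from Proposition~\ref{prop:path}.

Lemma~\ref{lem:glue} now produces a torsion system of $\cF'$-complete normed rings
\[
R'=R\times_{\rho_{\cF'}(\Phi R|_{\cF'})}\rho_{\cF'}B,
\]
together with an equivalence $\beta'\colon\Phi R'|_{\cF'}\simeq B|_{\cF'}$.

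By Proposition~\ref{prop:rho}, the restriction map $A\to B$ determines a map $A\to\Fix\rho_{\cF'}B$. This map and $\alpha$ become homotopic in $\Fix\rho_{\cF'}(\Phi R|_{\cF'})$. Indeed, such a homotopy can be specified on $\Orb_{\cF'}^\simeq$, where it is supplied by item~(4) on $\cF$ and by the definition of $g$ at $H$. We obtain a map $\alpha'\colon A\to\Fix R'$, and the construction provides the homotopy required in item~(4).

On $\cF$, the map $\alpha'$ agrees with $\alpha$. At $H$ it is the canonical map
\[
A_\Lambda(H)\longrightarrow A_\Lambda(H)^\wedge_I\times_{A_\Lambda(H)^\wedge_I[I^{-1}]}A_\Lambda(H)[I^{-1}],
\]
which is an equivalence. So $R'$ is an $\cF'$-model.
\end{proof}

\subsection{Removing the level structure}\label{sec:level}

We no longer invert $\ell$. A superscript $1$ will denote the stacks and diagrams defined as before, but over $\bZ$ and without level structure. The moduli stack of oriented elliptic curves is $0$-affine~\cite{MM}, and $\cX^1_K$ and $\cU^1_K$ are affine over it. Global sections therefore identify their quasi-coherent sheaves with modules, compatibly with tensor products. Consequently Theorem~\ref{thm:thom}, Lemma~\ref{lem:tate}(1), and Corollary~\ref{cor:unique} hold for $A_0^1$, which is the presheaf of fixed points of $\TMF_G$.

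\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:isog}]
Let $R$ be an $\Ab$-model. By Corollary~\ref{cor:unique}, $R_0$ is a $\Gamma$-equivariant normed refinement of $\TMF(\ell)_G$. This proves the second part of Theorem~\ref{thm:main}.

Write $\rho=\rho_\Ab$. The equivalence $\beta$ is adjoint to a map $R_0\to\rho B_0$, and forgetting the level structure gives a map $B_0^1\to B_0^{h\Gamma}$. Define an $\Ab$-complete normed ring by the pullback
\[
R^1=R_0^{h\Gamma}\times_{(\rho B_0)^{h\Gamma}}\rho B_0^1.
\]
As in the proof of Theorem~\ref{thm:model}, the map $\alpha$ and the restriction maps give a map $\alpha^1\colon A_0^1\to\Fix R^1$.

We claim that $\alpha^1$ is an equivalence at every abelian subgroup $K$. For an open set $U\subseteq\Spec\bZ$, put
\[
\Delta(U)=\fib\Big(\cO(\cX_K^1|_U)\longrightarrow\prod_{L\subseteq K}\cO(\cU_L^1|_U)^{h(K/L)}\Big).
\]
This is a Zariski sheaf of spectra. By Proposition~\ref{prop:rho} and Galois descent for $\Gamma$, the claim is that $\Delta(\Spec\bZ)\to\Delta(\Spec\bZ[1/\ell])$ is an equivalence.

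Suppose that $|G|$ is invertible on $U$. Sorting points by the image of $a$ then decomposes $\cX_K^1|_U$ as the disjoint union of the $\cU_L^1|_U$. The group $K/L$ acts trivially on the homotopy groups of $\cO(\cU_L^1|_U)$, and its order is invertible there, so passing to homotopy fixed points changes nothing. Hence $\Delta(U)=0$. Since $\Spec\bZ[1/\ell]$ and $\Spec\bZ[1/|G|]$ cover $\Spec\bZ$, the claim follows.

By Corollary~\ref{cor:unique}, the underlying $E_\infty$ $G$-ring of $R^1$ is $\TMF_G$. This proves Theorem~\ref{thm:main}.

The projection $R^1\to\rho B_0^1$ is adjoint to a map of diagrams $\Phi R^1|_\Ab\to B_0^1$. At each $K$ this is a map under $A_0^1(K)$, and both sides are the localization $A_0^1(K)[I^{-1}]$ by Lemma~\ref{lem:tate}(1). So it is an equivalence, which proves Theorem~\ref{thm:isog}.
\end{proof}

\section{Examples and applications}

We close with three consequences of the construction. Throughout, $\TMF_G$ carries the normed structure of Theorem~\ref{thm:isog}.

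\subsection{Modules and Tambara functors}

\begin{proof}[Proof of Corollary~\ref{cor:modules}]
Modules over a commutative monoid in orthogonal $G$-spectra have internal norms with the stated properties by~\cite[\S5.1]{BH2}. For a $G$-space $Y$, the cotensor $F(Y_+,\TMF_G)$ is again a normed ring, and so its $\underline\pi_0$ is a Tambara functor~\cite{Brun}.
\end{proof}

\subsection{The Frobenius of $\TMF$}

Theorem~\ref{thm:isog} also has a nonequivariant consequence. It identifies the Tate-valued Frobenius of Nikolaus and Scholze~\cite[\S IV.1]{NS} as a map of $E_\infty$ rings.

\begin{proposition}
For every prime $p$, the Frobenius $\TMF\to\TMF^{tC_p}$ is homotopic as an $E_\infty$ map to the composite
\[
\TMF\longrightarrow\cO(\cU^1_{C_p})\simeq\Phi^{C_p}\TMF_{C_p}\longrightarrow\TMF^{tC_p}.
\]
Here the first map classifies the curve $E/a(C_p^*)$, and the second is the canonical map to the Tate construction.
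\end{proposition}

\begin{proof}
The Borel completion of $\TMF_{C_p}$ is the unit map to $\rho_{\{e\}}$ of its underlying ring, so it is a map of normed rings. The geometric norm of a Borel ring is the Tate diagonal followed by multiplication, which is the Frobenius. The result follows from the naturality of geometric norms.
\end{proof}

\subsection{Zariski localization}

Finally, the obstacle described in~\cite{BH2} does occur for $\TMF_G$. Let $f\in\pi_0\TMF$ be a class that lifts the $j$-invariant. We regard it as a class in $\pi_0$ of the fixed points of $\TMF_G$ by pulling back along $(E,a)\mapsto E$.

\begin{proposition}\label{prop:nosheaf}
The map $\TMF_{C_2}\to\TMF_{C_2}[f^{-1}]$ does not refine to a map of normed rings.
\end{proposition}

\begin{proof}
If it did, the geometric norm of $f$ would be a unit in $\cO(\cU^1_{C_2})[f^{-1}]$. By Theorem~\ref{thm:isog}, no curve with $j\neq0$ could then be $2$-isogenous over $\mathbb C$ to a curve with $j=0$. But $\mathbb C/\bZ[\sqrt{-3}]$ is such a curve.
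\end{proof}

\begin{appendix}

\section{Two rigidity results}

In this appendix, we prove the two facts about the spaces $Z_K^\circ(S)$ that were used in Proposition~\ref{prop:path}. The notation is that of Section~\ref{sec:step}.

We need the spectral Serre--Tate theorem~\cite[7.0.1]{EllI}, which says the following. Let $\bar k\to k$ be a square-zero extension of connective $E_\infty$ rings by a connective module, with $p$ nilpotent in $\pi_0k$. Then the $\infty$-category of lifts to $\bar k$ of a strict elliptic curve over $k$ is equivalent to that of lifts of its $p$-divisible group.

\begin{lemma}\label{lem:padic}
For $S=(T_0)^\wedge_p$, the space $Z_K^\circ(S)$ is contractible.
\end{lemma}

\begin{proof}
We first describe the points of $Z_K(S)$. For a connective $\bZ$-module $M$, let $M^t=\tau_{\geq0}\fib(M\to M\otimes\bQ)$. This is the coreflection onto the connective modules with torsion homotopy groups. The finite abelian groups generate the latter category. By the Gabriel--Popescu theorem~\cite[C.2.1.6]{SAG}, the functor $M\mapsto\Map_\bZ(-,M)$ therefore embeds it fully faithfully into presheaves on finite abelian groups. Hence a point $z$ of $Z_K(S)$ consists of
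\begin{enumerate}
\item a point $(E',a')$ of $\cU_K(S)$,
\item a homomorphism $E^t\to(E')^t$ over $\tau_{\geq0}S$, and
\item a homotopy between the two resulting maps $P_H^t\to(E')^t(S)$.
\end{enumerate}
Here $E^t$ is the sum of the $q$-divisible groups of $E$ over all primes $q$.

Let $(E_K,a_K)$ be the quotient of $(E,a)$ that defines $c'$. The maps $P_H^t\to P_K^t$ and $E^t\to E_K^t$ both have fiber $(H/K)^*$, and both are \'etale locally surjective on $\pi_0$. So $E_K^t$ is the pushout of $E^t$ along $P_H^t\to P_K^t$, up to \'etale sheafification. Maps from a torsion object to $(E')^t$ are the same as maps to the sheaf $E'$. Items (2) and (3) thus amount to a homomorphism $f\colon E_K^t\to(E')^t$ under $P_K^t$. If $z$ lies in $Z_K^\circ(S)$, then $f$ is an isomorphism on underlying classical groups, and so it is an equivalence by flatness.

Fix such a point $z$. For a connective $\tau_{\geq0}S$-algebra $S'$, let $Y(S')$ be the space of equivalences $(E_K,a_K)\simeq(E',a')$ over $S'$ that respect level structures, together with an identification of the induced map on torsion with $f$. Then $Y(\tau_{\geq0}S)$ is the space of paths from $c'$ to $z$, and we must show that it is contractible.

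The space $Y(\pi_0S)$ is a point. It is nonempty because $z\in Z_K^\circ(S)$, and classical curves with level structure have no nontrivial automorphisms. Moreover, $Y$ is corepresented by a connective $\tau_{\geq0}S$-algebra. Indeed, strict elliptic curves with level $\ell$ structure are classified by a spectral Deligne--Mumford stack~\cite[2.4.1]{EllI} whose underlying classical stack is affine. The remaining data are limits of spaces of maps from finite flat schemes to affine ones. Let $\mathbb L$ be the relative cotangent complex of this algebra at the point of $Y(\pi_0S)$.

Let $k=\pi_0S/p$, let $M$ be a discrete $k$-module, and let $j\geq0$. We consider lifting problems along $k\oplus M[j]\to k$. By the Serre--Tate theorem, lifting a curve is the same as lifting its $p$-divisible group. The prime-to-$p$ torsion and the level structure are \'etale, and so they lift uniquely. Lifting $a_K$ is the same as lifting its restriction to $P_K^t$. This is because $P_K/P_K^t\simeq\bQ[2]$, while the fiber of $E'(k\oplus M[j])\to E'(k)$ has finitely many nonzero homotopy groups, all of them killed by $p$. It follows that $Y(k\oplus M[j])\to Y(k)$ is an equivalence. So $\Map(\mathbb L,M[j])$ is contractible for all such $M$ and $j$.

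By passing to extensions and inverse limits, the same holds when $M$ is one of the $p$-complete torsion-free modules $\pi_iS$. Each stage of the Postnikov tower of $\tau_{\geq0}S$ is a square-zero extension by a shift of such a module. Hence $Y(\tau_{\geq0}S)\simeq Y(\pi_0S)$, which is a point.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $S$ be a rational $E_\infty$ $T_0$-algebra with homotopy in even degrees. Then $Z_K^\circ(S)$ is simply connected, and for $i>0$ there are isomorphisms
\[
\pi_i\big(Z_K^\circ(S),c'\big)\cong\Der\big(\pi_*B_0(H),\pi_{*+i}S\big),
\]
natural in the object of $\cK$.
\end{lemma}

\begin{proof}
We may replace $B$ by its rationalization. In characteristic zero the torsion subgroups of an elliptic curve are \'etale. So $\pi_0B_0(K)$ is smooth over $\bQ$, and each $B_\Lambda(K)$ is \'etale over $B_0(K)$.

The graded algebra $\pi_*B_0(K)$ is then smooth and evenly graded, and its Andr\'e--Quillen cohomology vanishes in positive degrees. By obstruction theory for $E_\infty$ maps~\cite{GH}, the components of $\Map_\CAlg(B_0(K),S)$ correspond to maps of graded rings. Their homotopy groups are $\Der(\pi_*B_0(K),\pi_{*+i}S)$, and these vanish for odd $i$.

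The space of maps out of an \'etale algebra is discrete, and such a map is determined by its effect on $\pi_0$~\cite[7.5.4.6]{HA}. Hence $Z_K(S)\to\Map_\CAlg(B_0(K),S)$ is a covering space, and the points of a fiber are distinguished by their effect on the rings $\pi_0B_\Lambda(K)$. It follows that $Z_K^\circ(S)$ maps by an equivalence onto the component of $c'$.

Finally, isogenous curves in characteristic zero have the same deformations. So the maps $B_0(K)\to B_0(H)$ are \'etale. They therefore induce isomorphisms on derivations, and these are natural on $\cK$.
\end{proof}

\end{appendix}

\end{document}
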